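\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amscd}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{sublem}[theo]{Sublemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\Cok}{\mathrm{Cok}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}

\begin{abstract}
We prove that the Milnor--Chow homomorphism $\rho:K^M_n(A)\to H^n(A,\Z(n))$ is bijective for every semi--local ring $A$
with infinite residue fields, and for every semi--local ring if improved Milnor $K$--theory is used. The ring need not be
smooth or contain a field. This yields the norm residue isomorphism for all semi--local rings and the Gersten conjecture
for Milnor $K$--theory with finite coefficients on smooth schemes over Dedekind domains. The proof rests on a reciprocity
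law for symbols which are not in general position, and on an induction on $n$ which passes through singular rings.
\end{abstract}

\title{The Milnor--Chow homomorphism for arbitrary semi--local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

For a commutative ring $A$, products of units define a homomorphism
$$
\rho: K^M_n(A)\to H^n(A,\Z(n))
$$
from Milnor $K$--theory to motivic cohomology. If $A$ is essentially smooth over a field or a Dedekind domain, the target
is the higher Chow group $CH^n(A,n)$. For other rings we use the extension of this theory due to Elmanto--Morrow \cite{EM}
and Bouis \cite{Bo1}.

For fields $\rho$ is bijective \cite{NS,T}. For essentially smooth semi--local algebras over an infinite field,
surjectivity was proved in \cite{G,EVMS}, and Kerz and M\"uller-Stach \cite{KMS} gave a short proof by means of norms.
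Kerz then proved bijectivity \cite{Ke1}, and introduced improved groups $\hat K^M_n$ to deal with finite residue fields
\cite{Ke2}. Elmanto and Morrow extended the isomorphism to all local rings containing a field \cite[Theorem 7.12]{EM}.
Without a ground field, Bouis obtained it for henselian local rings and finite coefficients \cite[Theorem 2.21]{Bo2},
building on work of L\"uders and Morrow \cite{LM}. The introduction of \cite{Bo2} predicts the integral statement for all
local rings and records that it is open in mixed characteristic, even in the smooth case. We prove it here.

\begin{theo}\label{main}
Let $A$ be a semi--local ring and $n\ge 1$.
\begin{enumerate}
\item If the residue fields of $A$ are infinite, $\rho:K^M_n(A)\to H^n(A,\Z(n))$ is bijective.
\item For arbitrary residue fields, $\rho$ induces an isomorphism $\hat K^M_n(A)\cong H^n(A,\Z(n))$.
\end{enumerate}
\end{theo}

Semi--local means that there are finitely many maximal ideals; $A$ need not be noetherian. For local $A$ the map
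$K^M_n(A)\to \hat K^M_n(A)$ is onto \cite{Ke2}, so $\rho$ itself is surjective for every local ring.

Over a field one checks identities at the generic point. In mixed characteristic the required Gersten injectivity is not
known on either side of $\rho$, even for discrete valuation rings. Two arguments take its place. The first is a
reciprocity law for the norms of \cite{KMS,Ke1} which allows the entries of a symbol to have common zeros (section 2).
It reduces the theorem to principal ideal domains $W$ (section 3). The second shows that $K^M_n(W)$ satisfies Gersten
injectivity modulo a prime. It uses the theorem in degree $n-1$ for the singular rings $W\times_{W/\pi}W$ (section 4).
Homology stability for $GL_n$ then gives the integral statement.

Here are three applications. We abbreviate $H^i(A,\Z(n))$ to $H^i(A,n)$. The facts (M1)--(M5) are recalled in section 1.

\begin{coro}\label{etale}
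Let $A$ be semi--local, $n\ge1$, and $\nu>0$ an integer invertible in $A$. Then
$\hat K^M_n(A)/\nu\cong H^n_{\rm et}(A,\mu_\nu^{\otimes n})$. Moreover, for any prime power $\nu$, invertible or not,
$\hat K^M_n(A)/\nu$ is the syntomic cohomology group $H^n_{\rm syn}(A,\Z/\nu(n))$.
\end{coro}

{\em Proof.} We have $H^{n+1}(A,n)=0$ by Lemma \ref{resolution}. So the theorem gives
$\hat K^M_n(A)/\nu\cong H^n(A,\Z/\nu(n))$, and (M4) applies. \hfill $\Box$\\

For rings containing a field see \cite{Ke1,Ke2}, for $n=2$ see \cite{H}, and for the syntomic statement in the
$p$--henselian case see \cite{LM}.

\begin{coro}\label{gersten}
Let $A$ be a local ring, essentially smooth over a Dedekind domain, with quotient field $F$ and spectrum $X$.
For every $\nu>0$ the Gersten complex
$$
0\to \hat K^M_n(A)/\nu\to K^M_n(F)/\nu\to\bigoplus_{x\in X^{(1)}}K^M_{n-1}(k(x))/\nu\to\ldots
$$
is exact. If $A$ is a discrete valuation ring whose residue field $k$ satisfies $H^{n-2}(k,\Q(n-1))=0$, then
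$\hat K^M_n(A)\to K^M_n(F)$ is injective.
\end{coro}

{\em Proof.} As above, the complex is the Gersten complex of $H^n(A,\Z/\nu(n))$. Motivic cohomology with finite
coefficients satisfies the Gersten conjecture for such $A$ \cite[Theorem 1.2 and section 4]{Ge}. In the last assertion the
kernel is the image of the Gysin map $H^{n-2}(k,n-1)\to H^n(A,n)$. Its source is torsion, so it consists of Bocksteins of
classes with finite coefficients. On these classes the Gysin map vanishes by the result just quoted. \hfill $\Box$\\

The first assertion was known for $\nu$ prime to $(n-1)!$, and locally for the Nisnevich topology \cite{Lu,LM}. The
hypothesis on $k$ holds for finite fields, and Beilinson's conjecture predicts it for all fields of positive
characteristic. We do not prove integral Gersten injectivity without it.

\begin{coro}\label{K3}
Let $A$ be a regular local ring whose quotient field $F$ has characteristic zero. Every element of the kernel of
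$K_3(A)\to K_3(F)$ comes from the kernel of $\hat K^M_3(A)\to K^M_3(F)$.
\end{coro}

{\em Proof.} Connective $K$--theory is left Kan extended from smooth $\Z$--algebras \cite[Appendix A]{EHKSY}. Apply the
motivic filtration to the resolution of section 3.2. This gives an exact sequence $H^3(A,3)\to K_3(A)\to H^1(A,2)$,
natural in the local ring $A$. Its first term is $\hat K^M_3(A)$ by the theorem, and $K^M_3(F)\to K_3(F)$ is injective
\cite[VI.4]{W}. It therefore suffices to show $H^1(\Phi)=0$, where $\Phi$ is the fibre of $\Z(2)(A)\to\Z(2)(F)$.
By rational absolute purity \cite[14.4]{CD}, $\Phi\otimes\Q$ lies in degrees $\ge 3$. For a prime $l$ and $i\le0$ one has
$H^i(A,\Z/l(2))=H^i_{\rm et}(A[1/l],\mu_l^{\otimes2})$ by (M4) and \cite[Theorem 1.8]{BM}, so $H^0(\Phi/l)=0$.
Hence $H^1(\Phi)$ is both torsion and torsion free. \hfill $\Box$\\

The preprint \cite{O} announces a ramified regular local ring for which the first kernel is nonzero. Granting that result,
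which we have not checked and do not use, the Gersten conjecture for Milnor $K$--theory is false for general regular local
rings.

\section{The two sides of $\rho$}

\subsection{Motivic cohomology}

We use the following properties of the complexes $\Z(n)$ of \cite{Bo1}. The letter $l$ always denotes a prime.
\begin{itemize}
\item[(M1)] The $\Z(n)$ are Nisnevich sheaves and commute with filtered colimits of rings. The $\Z(n)[2n]$ are the graded
pieces of a multiplicative filtration of $K$--theory, which is complete on noetherian rings of finite dimension
\cite[Theorem C]{Bo1}. One has $H^1(A,1)=A^\times$ and $H^i(A,1)=0$ for $i\le0$ \cite[section 2.1]{Bo2}.
\item[(M2)] On ind--smooth algebras over a Dedekind domain, $\Z(n)$ is the Zariski sheafification of Bloch's cycle complex
\cite{BK}. In particular \cite{L}, for a prime element $\pi$ of a Dedekind domain $W$ there is a long exact sequence
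$$
H^{i-2}(W/\pi,n-1)\to H^i(W,n)\to H^i(W[1/\pi],n)\to H^{i-1}(W/\pi,n-1),
$$
whose last map is the tame symbol on symbols.
\item[(M3)] The functors $\tau^{\le 2n}\Q(n)$ and $\tau^{\le n}\Z/l(n)$ on all rings are left Kan extended from smooth
$\Z$--algebras \cite[Lemma 2.2, Proposition 2.7]{Bo2}. Hence they send an augmented semi--simplicial ring $P_\bullet\to A$
to a colimit diagram whenever $\Hom(S,P_\bullet)\to\Hom(S,A)$ is a weak equivalence for all smooth $\Z$--algebras $S$.
\item[(M4)] For $i\le n$ and any ring $A$, the group $H^i(A,\Z/l^r(n))$ is syntomic cohomology. If $l\in A^\times$ this is
$H^i_{\rm et}(A,\mu_{l^r}^{\otimes n})$. See \cite[Theorem 5.10]{Bo1}, which relies on the norm residue theorem \cite{V}.
\item[(M5)] For a field $k$ of characteristic $l$ and $i\ne n$ one has $H^i(k,\Z/l(n))=0$ \cite{GeL}.
\end{itemize}

\subsection{Milnor $K$--theory}

For any ring $A$, let $K^M_*(A)$ be the tensor algebra of $A^\times$ modulo the relations $\{a,1-a\}=0$ and $\{a,-a\}=0$.
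It is skew--commutative, and $\{a,a\}=\{a,-1\}$. For localizations of semi--local rings with infinite residue fields the
second relation is redundant \cite[section 2]{Ke1}.

A polynomial is {\sl primitive} if its coefficients generate the unit ideal. We write $A(t)$ and $A(t_1,t_2)$ for the
localizations of $A[t]$ and $A[t_1,t_2]$ at the primitive polynomials. If $A$ is semi--local, these rings are semi--local
with infinite residue fields. Following \cite{Ke2}, $\hat K^M_n(A)$ is the equalizer of the two maps
$K^M_n(A(t))\to K^M_n(A(t_1,t_2))$ given by $t\mapsto t_i$.

We need three results on a semi--local ring $A$ with infinite residue fields.
\begin{itemize}
\item[(K1)] $K^M_2(A)=K_2(A)$ \cite{vdK}. Since $K^M_*$ is defined by relations of degree two, it follows that $K^M_n$
commutes with finite products of such rings for $n\ge1$.
\item[(K2)] The group $H_n(GL(A),\Z)$ is generated by the image of $H_n(GL_{n-1}(A),\Z)$ and by the products of $n$
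classes from $H_1(GL_1(A),\Z)=A^\times$. There is a map $K_n(A)\to K^M_n(A)$ whose composite with $K^M_n(A)\to K_n(A)$ is
$\pm(n-1)!$ \cite{NS,Gu}.
\item[(K3)] Let $A'\subset A$ be factorial semi--local domains with infinite residue fields, such that the closed points
of $\Spec(A)$ map onto those of $\Spec(A')$. Let $0\ne f\in A'$ satisfy $A'/f=A/f$. Then
$$
K^M_n(A')\to K^M_n(A)\oplus K^M_n(A'[1/f])\to K^M_n(A[1/f])\to0
$$
is exact \cite[Theorem 3.1]{Ke1}.
\end{itemize}

The following identity underlies the symbols of Dennis and Stein \cite{DS}. In any ring, suppose that $u$, $c$,
$\phi=1-ua$, $v=1-u/c$ and $\psi=1-ca$ are units. Then
\begin{equation}\label{DS}
\{u,\phi\}=\{\phi/v,\psi\}-\{\phi,u-c\}.
\end{equation}
Indeed, $-(u/c)\psi/v$ and $\phi/v$ add up to $1$. Expand their symbol and use $\{u/c,v\}=0$, $\{-1/v,1/v\}=0$ and
$-cv=u-c$.

\subsection{The kernel and the cokernel of $\rho$}

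If $Y$ is integral and smooth over $\Z$, then $H^2(Y,2)$ injects into the cohomology of the function field, by the
coniveau spectral sequence for Bloch's complex. Hence the two defining relations of $K^M_*$ hold in motivic cohomology in
the universal cases. So $\rho$ is defined for all rings. Let $\Ker_n(A)$ and $\Cok_n(A)$ be its kernel and cokernel. These
functors commute with filtered colimits. The next lemma is the norm argument of \cite{Ke2}.

\begin{lem}\label{nagata}
Let $E$ be a functor from rings to abelian groups which commutes with filtered colimits, and let $A$ be semi--local.
\begin{enumerate}
\item If the residue fields of $A$ are infinite, $E(A)\to E(A(t))$ is injective.
\item Suppose that for each monic $h\in\Z[s]$ with discriminant invertible in $A$ there are compatible maps
$N_h:E(B[s]/h)\to E(B)$ for $B=A$ and $B=A(t)$, whose composite with restriction is $\deg h$. Then $E(A)$ is the
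equalizer of $E(A(t))\rightrightarrows E(A(t_1,t_2))$.
\end{enumerate}
\end{lem}

{\em Proof.} (1) For primitive $q$, the $A$--algebra $A[t][1/q]$ has an $A$--valued point.

(2) Let $x$ lie in the equalizer. It is defined over some $A[t][1/q]$, and $x(t_1)=x(t_2)$ holds after inverting a
primitive multiple $q'$ of $q(t_1)q(t_2)$. Choose a separable monic $h$ of large degree $e$ which is irreducible modulo
each positive residue characteristic of $A$. The residue fields of $A'=A[s]/h$ are then large, so $q'(t,a)$ is primitive
for some $a\in A'$. Thus $x=x(a)$ over $A'(t)=A(t)[s]/h$, and $ex=N_h(x(a))$ comes from $E(A)$. Similarly, an element of
$E(A)$ which dies over $A(t)$ dies over $A'$, so it is killed by $e$. Now use two consecutive values of $e$.
\hfill $\Box$\\

We count fields among the principal ideal domains.

\begin{lem}\label{pid}
Let $W$ be a semi--local principal ideal domain with infinite residue fields and quotient field $F$.
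\begin{enumerate}
\item $H^i(W,n)=0$ for $i>n$.
\item $K^M_2(W)$ maps isomorphically to the kernel of the tame symbols on $K^M_2(F)$, and $\rho$ is bijective for $n\le2$.
\item $\Ker_n(W)$ is killed by $(n-1)!$, and $\Cok_n(W)$ is torsion.
\end{enumerate}
\end{lem}

{\em Proof.} The symbols $\{\pi,u_2,\ldots,u_n\}$ with $u_i\in W^\times$ show that
$K^M_n(F)\to\bigoplus_\pi K^M_{n-1}(W/\pi)$ is onto. With (M2) this gives (1). For $n=3$, together with Quillen's
localization sequence, it shows that $K_2(W)$ is the kernel of the tame symbols. So is $H^2(W,2)$ by (M2). Now (K1) and
(M1) give (2).

For (3) we follow \cite{NS}. By (1) and (M1), the $j$--th step of the motivic filtration of $K(W)$ is $j$--connective,
with lowest homotopy group $H^j(W,j)$. Hence $K^M_*(W)\to K_*(W)$ factors through $\rho$, and (K2) bounds the kernel.
Evaluation of the universal Chern class $c_n$ gives a map $H_n(GL(W),\Z)\to H^n(W,n)$. It vanishes on
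$H_n(GL_{n-1}(W),\Z)$. By the Whitney formula it sends the product of the classes $a_1,\ldots,a_n$ to
$\pm\rho\{a_1,\ldots,a_n\}$. So its image lies in that of $\rho$, by (K2). On the other hand, its composite with the
Hurewicz map is a nonzero multiple of the $n$--th component of the Chern character isomorphism
$K_n(W)_\Q\cong\bigoplus_jH^{2j-n}(W,\Q(j))$ \cite{CD,Sp}. It is therefore rationally surjective. \hfill $\Box$

\section{Symbols in special position}

In this section $R$ is a noetherian factorial semi--local domain with infinite residue fields, and $n\ge1$. The goal is
Proposition \ref{affine}.

\subsection{Norms}

Let $K^t_n(R)$ be the group of \cite[section 2]{KMS}. It is generated by tuples whose entries are units of $R$ or monic
irreducible polynomials in $R[t]$, any two of the polynomials being equal or comaximal. It carries tame symbols
$\partial_P$, for $P$ monic irreducible, and $\partial_\infty$. They are normalized by
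$\partial_P\{P,x_2,\ldots,x_n\}=\{\bar x_2,\ldots,\bar x_n\}$, with $1/t$ in place of $P$ at infinity.
Kerz \cite[section 4]{Ke1} proved that
$$
0\to K^M_{n+1}(R)\to K^t_{n+1}(R)\to\bigoplus_P K^M_n(R[t]/P)\to0
$$
is exact. As in \cite{BT}, there are thus unique maps $N_P:K^M_n(R[t]/P)\to K^M_n(R)$ such that
\begin{equation}\label{rec}
\partial_\infty+\sum_P N_P\,\partial_P=0\qquad\text{on } K^t_{n+1}(R).
\end{equation}
They commute with the base change $R\to R(c)$, where $c$ is a variable. Applying (\ref{rec}) to $\{P\}x$ gives
$N_P(x)=\deg(P)\,x$ for $x\in K^M_n(R)$.

We also need the usual Gysin maps in motivic cohomology. Let $\HH$ be the cohomology theory represented, over any scheme,
by the pull--back of Spitzweck's ring spectrum \cite{Sp}. It is homotopy invariant, and cohomology with supports in a
closed subscheme $Z$ is a module over the cohomology of $Z$. There is a natural multiplicative map $H\to\HH$, which is
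bijective on ind--smooth algebras over Dedekind domains \cite{Bo1,BK,BEM}. We also write $\rho$ for the resulting map to
$\HH$.

Let $B$ be a ring, $h\in B[t]$ monic, and $Z=V(h)\subset\mathbb P^1_B$. The unit $h$ on $\mathbb A^1_B\setminus Z$ has a
boundary $\vartheta_h\in\HH^2_Z(\mathbb P^1_B,1)$. Define $\vartheta_\infty$ in the same way from $1/t$. The cohomology of
$\mathbb P^1_B$ is free over that of $B$ with basis $1,\vartheta_\infty$. For $z\in\HH^i(B[t]/h,n)$ let
$N_h(z)\in\HH^i(B,n)$ be the coefficient of $\vartheta_\infty$ in $\vartheta_hz$. These maps commute with base change, and
$N_{gh}=N_g+N_h$ for comaximal $g,h$. Forgetting supports we have $\vartheta_h=\deg(h)\vartheta_\infty$, so
$N_h(x)=\deg(h)\,x$ for $x\in\HH^i(B,n)$.

\begin{lem}\label{compatible}
For monic irreducible $P\in R[t]$ one has $\rho N_P=N_P\rho$.
\end{lem}

{\em Proof.} A generating tuple $\xi$ of $K^t_{n+1}(R)$ defines a cohomology class on the complement in $\mathbb P^1_R$ of
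finitely many disjoint divisors $V(P)$ and $\infty$. Near $V(P)$ this class is $\{P\}\alpha+\beta$, where $\alpha,\beta$
are sums of symbols of units along $V(P)$. Its boundary there is $\vartheta_P\,\rho(\partial_P\xi)$, and similarly at
infinity. The boundaries add up to zero on $\mathbb P^1_R$. Hence
$\rho\partial_\infty+\sum_PN_P\rho\partial_P=0$. Compare with (\ref{rec}) and use that $\bigoplus\partial_P$ is onto.
\hfill $\Box$

\subsection{A reciprocity law}

\begin{sublem}\label{generic}
Let $p,q\in R[t]$ be comaximal, with $p$ monic of positive degree and $\deg q<\deg p$. Then $p+cq\in R(c)[t]$ is
irreducible and comaximal with every monic polynomial of $R[t]$.
\end{sublem}

{\em Proof.} It is irreducible in $R[t,c]$, being linear in $c$ with coprime coefficients. Comaximality can be tested over
the fields $\kappa(c)$, with $\kappa$ a residue field of $R$. There a root of $p+cq$ which is algebraic over $\kappa$
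would be a common root of $p$ and $q$. \hfill $\Box$\\

Fix a monic $U\in R[t]$. Its irreducible factors need {\em not} be comaximal. Let $\mathcal P$ be a finite set of monic
irreducible polynomials which are pairwise comaximal and comaximal with $U$. Let $\Lambda$ be the ring obtained from $R[t]$
by inverting $U$ and the members of $\mathcal P$. For $P\in\mathcal P$, each unit of $\Lambda$ is a power of $P$ times a
unit along $V(P)$. So Serre's construction, as in \cite[Proposition 2.4]{KMS}, gives
$\partial_P:K^M_{n+1}(\Lambda)\to K^M_n(R[t]/P)$. Put
$$
\mathrm{Res}=\sum_{P\in\mathcal P}N_P\,\partial_P:\ K^M_{n+1}(\Lambda)\to K^M_n(R).
$$
This is compatible with enlarging $\mathcal P$ and with $R\to R(c)$.

\begin{lem}\label{modulus}
Let $0\le r\le n$, and let $u_1,\ldots,u_r$ be monic irreducible factors of $U$, with repetitions allowed. Let
$f_{r+1},\ldots,f_n$ lie in the group generated by $R^\times$ and $\mathcal P$. Let $g,h$ be comaximal products of members
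of $\mathcal P$, of the same positive degree, such that $u_1\cdots u_r$ divides $h-g$. Then
$$
\mathrm{Res}\{g/h,u_1,\ldots,u_r,f_{r+1},\ldots,f_n\}=0.
$$
\end{lem}

{\em Proof.} We use induction on $r$, for all $R$ and $\mathcal P$ at once. Put $\phi=g/h$. For $r=0$ the symbol is defined
in $K^t_{n+1}(R)$. Its tame symbol at infinity vanishes because $\phi(\infty)=1$, so (\ref{rec}) applies.

Let $r>0$. By Lemma \ref{nagata}(1) it suffices to prove the equation over $R(c)$. Put $u=u_1$ and $w=(h-g)/u$. Then $w$
is comaximal with $h$ and has smaller degree. By the sublemma
$$
P_1=u-c\qquad\text{and}\qquad P_2=h-cw
$$
are irreducible, and comaximal with $U$ and with the members of $\mathcal P$. They are comaximal with each other since
$P_2\equiv g$ modulo $P_1$. Add them to $\mathcal P$. Formula (\ref{DS}), with $a=w/h$, $v=-P_1/c$ and $\psi=P_2/h$, reads
$$
\{\phi,u\}=\{P_2/h,\phi/v\}+\{\phi,P_1\}.
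$$
Both $\phi/v$ and $P_1$ lie in the group generated by $R(c)^\times$ and $\mathcal P$, and $u_2\cdots u_r$ divides
$h-P_2=cw$. After multiplication by the remaining entries, both terms are therefore covered by the case $r-1$.
\hfill $\Box$

\begin{prop}\label{weil}
Let $a_0,\ldots,a_e\in R$, with $e\ge n\deg U$, be such that all $U(a_j)$ and all $a_j-a_{j'}$ for $j\ne j'$ are units.
Put $g=\prod_j(t-a_j)$ and $h=g+cU^n$. Let $x$ belong to $K^M_n(R[t][1/U])$ or to $\HH^i(R[t][1/U],n)$. Then over $R(c)$
one has
$$
\sum_j x(a_j)=N_h(x|_{V(h)}).
$$
\end{prop}

{\em Proof.} By the sublemma we may work over $R(c)$ with $\mathcal P=\{t-a_0,\ldots,t-a_e,h\}$. In Milnor $K$--theory,
$x$ is a sum of symbols whose entries are constants or monic irreducible factors of $U$. Lemma \ref{modulus} gives
$\mathrm{Res}(\{g/h\}x)=0$, which is the assertion.

In motivic cohomology let $\lambda$ be a variable. The zero locus of $g+\lambda U^n$ misses $V(U)$, so we obtain a class
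$N_{g+\lambda U^n}(x)\in\HH^i(R[\lambda],n)=\HH^i(R,n)$. Evaluate it at $\lambda=0$ and at $\lambda=c$. \hfill $\Box$

\subsection{Affine space}

Let $T=(T_1,\ldots,T_d)$, and let $R\{T\}$ be the localization of $R[T]$ at the polynomials $G$ with $G(0)\in R^\times$.

\begin{prop}\label{affine}
Let $E=K^M_n$. If $R$ is essentially smooth over $\Z$, allow also $E=H^i(-,n)$ and $E=\Cok_n$. Let $f\in R[T]$ be
primitive. If $x\in E(R\{T\})$ vanishes in $E(R\{T\}[1/f])$, then $x(0)=0$ in $E(R)$.
\end{prop}

{\em Proof.} Choose $G$ with $G(0)\in R^\times$ such that $x$ is defined over $R[T][1/G]$ and vanishes over $R[T][1/Gf]$.
Choose $b\in R^d$ with $G(b)f(b)\in R^\times$, and substitute $T=tb/(1+t)$. The polynomial
$\tilde G=(1+t)^{\deg G}G(tb/(1+t))$ has leading coefficient $G(b)$ and constant term $G(0)$. The analogous polynomial
$\tilde f$ has leading coefficient $f(b)$. Put $U=(1+t)\tilde G/G(b)$. We obtain an element of $E(R[t][1/U])$, still called
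$x$, which has the same value at $0$ and vanishes where $\tilde f$ is invertible.

Take $a_0=0$, and choose $a_1,\ldots,a_e$ as in Proposition \ref{weil} such that $\tilde f(a_j)$ is a unit for $j\ge1$.
The formula of that proposition also holds for cokernels of $\rho$, by Lemma \ref{compatible}. We have $x(a_j)=0$ for
$j\ge1$. We also have $x|_{V(h)}=0$, because $h$ is comaximal with $\tilde f$. Thus $x(0)$ vanishes over $R(c)$, and hence
over $R$ by Lemma \ref{nagata}(1). \hfill $\Box$

\section{Reduction to dimension one}

\subsection{Smooth rings}

Let $A$ be a semi--local domain, essentially smooth over $\Z$, with infinite residue fields. Each closed point of
$\Spec(A)$ lies on a unique component of its fibre over $\Spec(\Z)$. Let $V$ be the semi--local ring of the generic points
of these components. It is a principal ideal domain with infinite residue fields.

The next statement is of the type introduced by Gillet and Levine \cite{GiL}. See \cite{Ge} for motivic cohomology and
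\cite{Lu} for a related result on Milnor $K$--theory. The base change to $A$ in the proof is a standard device,
cf.\ \cite{OP}, and (K3) is used as in \cite{Ke1}.

\begin{prop}\label{relative}
The map $E(A)\to E(V)$ is injective for $E=K^M_n$, $E=H^i(-,n)$ and $E=\Cok_n$.
\end{prop}

{\em Proof.} Let $x$ lie in the kernel. It dies over $A[1/f]$ for some $f\in A\cap V^\times$. Such an $f$ has no common
factor in $A$ with any prime number, so $A/f$ is flat over $\Z$. Write $A$ as a semi--local ring of an integral closed
subscheme $X\subset\mathbb A^N_\Z$, smooth of relative dimension $d$. We may assume $d\ge1$, since otherwise $A=V$. Let $Z$
and $\bar Z$ be the schematic closures of $\Spec(A/f)$ in $X$ and in $\mathbb P^N_\Z$. By flatness all fibres of $\bar Z$
have dimension $<d$.

Now extend the base from $\Z$ to $A$. Translate so that the tautological section $\sigma$ of $X_A$ is the origin of
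$\mathbb A^N_A$. Over a residue field $\kappa$ of $A$, a general $d$--tuple of linear forms defines a map
$X_\kappa\to\mathbb A^d_\kappa$ which is \'etale at the origin, and its zero locus in $\mathbb P^N_\kappa$ meets
$\bar Z_\kappa$ at most in the origin. Lift such tuples simultaneously to $A$. The centre of the resulting projection to
$\mathbb P^d_A$ misses $\bar Z_A$, since it does so on the closed fibres. Hence $Z_A\to\mathbb A^d_A$ is finite.

Put $B'=A\{T\}$, and let $B$ be the semi--local ring of $X_A$ at the closed points of $\sigma$. Both are regular
semi--local domains, hence factorial. The map $B'\to B$ is essentially \'etale and identifies closed points and their
residue fields. The projection to $X$ gives a map $p:A\to B$ with $\sigma^*p=\mathrm{id}$. We write $f$ for $p(f)$.

The scheme $Z_A\times_{\mathbb A^d_A}\Spec(B')$ is finite over $B'$, and its closed points lie on $\sigma$. So it equals
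$\Spec(B/f)$. By Nakayama's lemma $B'\to B/f$ is onto. Let $I$ be the kernel. Then $\Spec(B/f)\to\Spec(B/IB)$ is a section
of the essentially \'etale map to $\Spec(B'/I)$, so it is an open and closed immersion. It contains all closed points,
whence $IB=fB$. By faithful flatness $I$ is invertible, so $I=(f')$ with $f'\in A[T]$. This polynomial is primitive because
the fibres of $Z$ have dimension $<d$. We have obtained
$$
f'B=fB\qquad\text{and}\qquad B'/f'=B/f'.
$$

We claim that $p(x)$ is the image of some $x'\in E(B')$ which dies over $B'[1/f']$. For $K^M_n$ this is (K3), and for
$H^i(-,n)$ it is Nisnevich descent. For $\Cok_n$, represent $p(x)$ by $y\in H^n(B,n)$. By (K3) its restriction to
$B[1/f']$ is $\rho(\xi_1)+\rho(\xi_2)$, with $\xi_1\in K^M_n(B)$ and $\xi_2\in K^M_n(B'[1/f'])$. By Nisnevich descent
$y-\rho(\xi_1)$ and $\rho(\xi_2)$ come from a common class over $B'$. This proves the claim.
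Now $x=\sigma^*p(x)=x'(0)$, and this is zero by Proposition \ref{affine}. \hfill $\Box$

\begin{coro}\label{vanishing}
If $P$ is semi--local and ind--smooth over $\Z$, then $H^i(P,n)=0$ for $i>n$.
\end{coro}

{\em Proof.} The ring $P$ is a filtered colimit of semi--local essentially smooth rings $B$. By Lemma \ref{nagata}(2),
with the norms of section 2.1, $H^i(B,n)$ injects into $H^i(B(t),n)$. Apply Proposition \ref{relative} and
Lemma \ref{pid}(1) to the components of $B(t)$. \hfill $\Box$

\subsection{Arbitrary rings}

The passage to singular rings follows \cite{LM,EM,Bo2} and goes back to Hoobler \cite{H}. A {\sl resolution} of $A$ is an
augmented semi--simplicial ring $P_\bullet\to A$ such that each $P_j$ is ind--smooth over $\Z$, and the map from $P_j$ to
its matching object $M_j$ is a henselian surjection. Here $M_0=A$, $M_1=P_0\times_AP_0$, and so on. A functorial resolution
is obtained by letting $P_j$ be the henselization of the polynomial ring on the set $M_j$ along the kernel of its map to
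$M_j$. The maps $P_j\to A$ are onto and detect units. So if $A$ is semi--local, then $P_j$ is semi--local with the same
residue fields.

\begin{lem}\label{resolution}
Let $P_\bullet$ be a resolution of a semi--local ring $A$, and $n\ge1$. Then the colimit of $\Z(n)(P_\bullet)$ is
$\tau^{\le n}\Z(n)(A)$, and $H^{n+1}(A,n)=0$. For $E=H^n(-,n)$ and for $E=K^M_n$ the sequence
$E(P_1)\to E(P_0)\to E(A)\to0$ is exact.
\end{lem}

{\em Proof.} Points of smooth algebras lift along henselian surjections, so (M3) applies to $P_\bullet$. By Corollary
\ref{vanishing} the complexes $\Z(n)(P_j)$ lie in degrees $\le n$. Let $Q$ be the cone of the map from their colimit to
$\Z(n)(A)$. By (M3), $Q\otimes\Q$ lies in degrees $>2n$, and $Q/l$ lies in degrees $>n$ for every $l$. For $i\le n+1$ the
group $H^i(Q)$ is therefore both torsion and torsion free. This proves the assertions on motivic cohomology. For $K^M_n$,
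note that units and the defining relations lift from $A$ to $P_0$, and that two lifts of a unit are the faces of a unit of
$P_1$. \hfill $\Box$

\begin{prop}\label{reduction}
Fix $n\ge1$. Suppose that $\rho$ is bijective in degree $n$ for all semi--local principal ideal domains which are
essentially smooth over $\Z$ and have infinite residue fields. Then Theorem \ref{main} holds in degree $n$.
\end{prop}

{\em Proof.} By Proposition \ref{relative} and (K1), $\rho$ is bijective for all semi--local essentially smooth
$\Z$--algebras with infinite residue fields. Passing to colimits, it is bijective for $P(t)$ whenever $P$ is semi--local
and ind--smooth. If the residue fields of $P$ are infinite, Lemma \ref{nagata}(1) for $\Ker_n$ and $\Cok_n$ shows that it
is bijective for $P$. Lemma \ref{resolution} now gives part (1) of the theorem.

For part (2) it suffices to verify the hypothesis of Lemma \ref{nagata}(2) for $E=H^n(-,n)$. Let $h$ and $B$ be as there,
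and let $P_\bullet$ be the functorial resolution of $B$. Since $P_j[s]/h$ is finite \'etale over $P_j$, the ring
$P_\bullet[s]/h$ is a resolution of $B[s]/h$. By Lemma \ref{resolution}, the norms $E(P_j[s]/h)\to E(P_j)$ of section 2.1
induce the required map $E(B[s]/h)\to E(B)$. \hfill $\Box$

\section{Principal ideal domains}

Let $n\ge3$ and $m=n-1$. {\em Throughout this section we assume Theorem \ref{main} in degree $m$.} Let $W$ be a semi--local
principal ideal domain with infinite residue fields, whose quotient field $F$ has characteristic zero. Assume that $W$
contains a primitive $l$--th root of unity $\zeta$. We view $\zeta$ as an element of $H^0(W,\Z/l(1))$, and write
$k_m=K^M_m/l$. By assumption and Lemma \ref{resolution},
\begin{equation}\label{induction}
k_m(A)=H^m(A,\Z/l(m))
\end{equation}
for all semi--local $A$ with infinite residue fields.

In 4.1 and 4.2 we fix a prime element $\pi$ of $W$, with residue field $k$. We shall show that
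$K^M_n(W)/l\to K^M_n(W[1/\pi])/l$ is injective. The analogue for Quillen $K$--theory is proved in \cite{Gi,GeL} with the
localization sequence, which is not available here.

\subsection{Fibre products over the residue field}

Let $D_j=W\times_k\cdots\times_kW$, with $j+1$ factors. These are semi--local rings with infinite residue fields. They form
a simplicial ring whose face maps $d_i$ omit a factor. Put $\delta=\sum(-1)^id_i$.

\begin{lem}\label{cech}
The sequence $k_m(D_2)\stackrel{\delta}{\to}k_m(D_1)\stackrel{\delta}{\to}k_m(W)$ is exact.
\end{lem}

{\em Proof.} Let $W^h$ be the henselization of $W$ at $(\pi)$, let $F^h$ be its quotient field, and put
$D^h_j=D_j\otimes_WW^h$. We first prove exactness for $D^h_\bullet$. If $l$ is invertible in $k$, then
$k_m(D_j^h)=k_m(k)$ and the assertion is clear. Suppose $\mathrm{char}(k)=l$. For smooth $S$, the simplicial set
$\Hom(S,D^h_\bullet)$ is the \v Cech nerve of the surjection $\Hom(S,W^h)\to\Hom(S,k)$. So (M3) gives a first quadrant
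spectral sequence
$$
E^2_{a,b}=H_a\big(H^{m-b}(D^h_\bullet,\Z/l(m))\big)\Longrightarrow H^{m-a-b}(k,\Z/l(m)).
$$
By (\ref{induction}) the homology in question is $E^2_{1,0}$. It is a quotient of $H^{m-1}(k,\Z/l(m))$, which vanishes by
(M5).

Next we show that
\begin{equation}\label{separated}
k_m(D_1)\to k_m(W[1/\pi])^{\oplus2}\oplus k_m(D_1^h)
\end{equation}
is injective. We have $D_1[1/\pi]=W[1/\pi]^2$ and $D_1^h[1/\pi]=(F^h)^2$. By (\ref{induction}) and Nisnevich descent it
suffices that
$$
H^{m-1}(W[1/\pi],\Z/l(m))\to H^{m-1}(F^h,\Z/l(m))
$$
be onto. The target is $\zeta\cdot K^M_{m-1}(F^h)/l$ by (M4). Since $\mathrm{char}(F)=0$, each element of $W^h$
sufficiently close to $1$ is the $l$--th power of an element of $1+\pi W^h$. By approximation $W[1/\pi]^\times$ therefore
maps onto $(F^h)^\times/l$, which proves the injectivity. The same approximation shows that $k_m(D_2)\to k_m(D^h_2)$ is
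onto.

Now let $y\in k_m(D_1)$ with $\delta y=0$. After subtracting a boundary we may assume that $y$ vanishes over $D_1^h$.
Then $z=d_0y=d_1y$ vanishes over $W^h$. Hence $y$ and the diagonal image of $z$ in $k_m(D_1)$ have the same image under
(\ref{separated}), so they are equal. The latter element is the boundary of the diagonal image of $z$ in $k_m(D_2)$.
\hfill $\Box$

\subsection{Multiplication by $\{\pi\}$}

Let $U^1$ be the kernel of $W^\times\to k^\times$. For $u\in U^1$ the symbol $\{\pi,u\}\in K^M_2(F)$ has trivial tame
symbols. By Lemma \ref{pid}(2) it comes from a unique element $[u]\in K^M_2(W)$, and $u\mapsto[u]$ is a homomorphism.

Relations among the products $[u]z$ cannot be checked over $F$. We check them instead after replacing $\pi$ by a variable
$s$. Put $B=W\{s-\pi\}$, and denote the evaluation $B\to W$, $s\mapsto\pi$, by a bar.

\begin{lem}\label{lifting}
Let $\phi_i\in B^\times\cap(1+sB)$ and $z_i\in K^M_*(B)$. If $\sum\{s,\phi_i\}z_i=0$ in $K^M_*(B[1/s])$, then
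$\sum[\bar\phi_i]\bar z_i=0$ in $K^M_*(W)$.
\end{lem}

{\em Proof.} For a unit $\phi=1-sa$ of $B$, choose $c\in W^\times$ such that $v=1-s/c$ and $\psi=1-ca$ are units of $B$.
By (\ref{DS}) the element
\begin{equation}\label{lift}
\{\phi/v,\psi\}-\{\phi,s-c\}\in K^M_2(B)
\end{equation}
restricts to $\{s,\phi\}$ over $B[1/s]$. Consequently it evaluates to $[\bar\phi]$. So $\sum[\bar\phi_i]\bar z_i$ is the
value of an element of $K^M_*(B)$ which dies over $B[1/s]$. As $s$ is a primitive polynomial in $s-\pi$,
Proposition \ref{affine} applies. \hfill $\Box$

\begin{lem}\label{divisible}
Let $u_i\in U^1$ and $z_i\in K^M_{m-1}(W)$. If $\sum\{u_i\}z_i\in l\,K^M_m(W)$, then $\sum[u_i]z_i\in l\,K^M_n(W)$.
\end{lem}

{\em Proof.} For units $(a_1,b_1),\ldots,(a_m,b_m)$ of $D_1$ put
$$
\tau\big((a_1,b_1),\ldots,(a_m,b_m)\big)=\sum_{i=1}^m(-1)^{i-1}[b_i/a_i]\,\{b_1,\ldots,b_{i-1},a_{i+1},\ldots,a_m\}.
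$$
This is multilinear. Suppose that $\tilde a_i,\tilde b_i\in B^\times$ lift $a_i,b_i$ and are congruent modulo $s$. The
corresponding sum over $B[1/s]$, with $\{s,\tilde b_i/\tilde a_i\}$ in place of $[b_i/a_i]$, telescopes to
\begin{equation}\label{telescope}
\{s\}\big(\{\tilde b_1,\ldots,\tilde b_m\}-\{\tilde a_1,\ldots,\tilde a_m\}\big).
\end{equation}
Lift a pair $\alpha=(a,a+\pi\beta)$ to $(a,a+s\beta)$. This rule commutes with $\alpha\mapsto1-\alpha$ and with
$\alpha\mapsto-\alpha$. So (\ref{telescope}) vanishes on the defining relations of $K^M_m(D_1)$. By Lemma \ref{lifting} we
obtain a homomorphism $\tau:K^M_m(D_1)\to K^M_n(W)$.

Similarly lift a unit $(a,a+\pi\beta,a+\pi\gamma)$ of $D_2$ to $(a,a+s\beta,a+s\gamma)$. For a symbol over $D_2$, the
alternating sum of the three expressions (\ref{telescope}) is zero. So $\tau\delta=0$ on $K^M_m(D_2)$, again by
Lemma \ref{lifting}.

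Consider $y=\sum\{(1,u_i)\}z_i\in K^M_m(D_1)$, where $W$ is embedded diagonally. Then $\delta y=\sum\{u_i\}z_i$ and
$\tau y=\sum[u_i]z_i$. By Lemma \ref{cech}, $y$ is a boundary modulo $l$. Hence $\tau y$ is divisible by $l$.
\hfill $\Box$

\begin{prop}\label{modl}
The map $K^M_n(W)/l\to K^M_n(W[1/\pi])/l$ is injective.
\end{prop}

{\em Proof.} Following Serre, adjoin to $K^M_*(W)$ a skew--commuting element $\Pi$ of degree one with $\Pi^2=\Pi\{-1\}$.
The resulting ring $K^M_*(W)[\Pi]$ is free over $K^M_*(W)$ with basis $1,\Pi$. Let $J$ be the $K^M_*(W)$--submodule
generated by the central elements $\Pi\{u\}-[u]$, for $u\in U^1$.

We claim that $J$ is an ideal. One has $\Pi(\Pi\{u\}-[u])=\Pi(\{-1,u\}-[u])$. Lift $u$ to $\phi\in1+sB$. In the notation of
(\ref{lift}),
$$
\{-1,\phi\}-\{s,\phi\}=\{\phi,c-s\}+\{v/\phi,\psi\}.
$$
Write the right side as $\{\phi_1\}z_1+\{\phi_2\}z_2$, with $\phi_1=\phi$ and $\phi_2=v/\phi$ in $1+sB$. The left side is
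killed by $\{s\}$, so $\sum[\bar\phi_i]\bar z_i=0$ by Lemma \ref{lifting}. Thus
$$
\Pi(\{-1,u\}-[u])=\sum(\Pi\{\bar\phi_i\}-[\bar\phi_i])\bar z_i\in J,
$$
which proves the claim.

For $w\in W^\times$ send $\pi^iw$ to $i\Pi+\{w\}$. We check that this defines a ring homomorphism
$$
\theta:K^M_*(W[1/\pi])\to K^M_*(W)[\Pi]/J.
$$
The relation $\{a,-a\}=0$ already holds in $K^M_*(W)[\Pi]$. So does $\{a,1-a\}=0$ if $a$ and $1-a$ are units of $W$.
If $a=\pi^iw$ with $i>0$, then $u=1-a$ lies in $U^1$, and $(i\Pi+\{w\})\{u\}\equiv i[u]+\{w,u\}$ modulo $J$. This element of
$K^M_2(W)$ vanishes over $F$, so it is zero by Lemma \ref{pid}(2). The remaining cases follow from skew--commutativity and
$1-a=-a(1-a^{-1})$.

Suppose that $x\in K^M_n(W)$ becomes divisible by $l$ over $W[1/\pi]$. Applying $\theta$ gives an equation
$$
x=l(x_0+\Pi x_1)+\sum(\Pi\{u_i\}-[u_i])z_i
$$
in $K^M_*(W)[\Pi]$. Comparing coefficients we find $\sum\{u_i\}z_i=-lx_1$ and $x=lx_0-\sum[u_i]z_i$.
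By Lemma \ref{divisible}, $x$ is divisible by $l$. \hfill $\Box$

\subsection{Torsion}

We write $M[l]$ for the $l$--torsion of an abelian group $M$.

\begin{lem}\label{torsion}
The map $\rho:K^M_n(W)[l]\to H^n(W,n)[l]$ is surjective.
\end{lem}

{\em Proof.} Let $\pi_1,\ldots,\pi_r$ be the primes of $W$ dividing $l$, and put $W'=W[1/l]$. By (M2) and
(\ref{induction}), the group $H^m(W',\Z/l(m))$ is generated by the images of $K^M_{n-1}(W)$ and of the groups
$\{\pi_j\}K^M_{n-2}(W)$. By (M4), multiplication by $\zeta$ maps it isomorphically to $H^{n-1}(W',\Z/l(n))$.

By (M2) and (M5), the restriction $H^{n-1}(W,\Z/l(n))\to H^{n-1}(W',\Z/l(n))$ is injective. For the same reason each
$\zeta\{\pi_j\}$ extends to a class in $H^1(W,\Z/l(2))$. It follows that
$$
H^{n-1}(W,\Z/l(n))=H^0(W,\Z/l(1))\,K^M_{n-1}(W)+H^1(W,\Z/l(2))\,K^M_{n-2}(W).
$$
Applying the Bockstein, we get
$$
H^n(W,n)[l]=H^1(W,1)[l]\,K^M_{n-1}(W)+H^2(W,2)[l]\,K^M_{n-2}(W).
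$$
Since $\rho$ is bijective in degrees one and two, the lemma follows. \hfill $\Box$

\begin{prop}\label{notorsion}
The groups $\Ker_n(W)$ and $\Cok_n(W)$ have no $l$--torsion.
\end{prop}

{\em Proof.} Invert the primes of $W$ one after another. By Proposition \ref{modl}, $K^M_n(W)/l$ injects into
$K^M_n(F)/l=H^n(F,n)/l$. So $\rho$ is injective modulo $l$.

Let $y\in H^n(W,n)$ with $ly=\rho(x)$. Then $x=lx'$ for some $x'$. By Lemma \ref{torsion} we have $y-\rho(x')=\rho(x'')$
with $lx''=0$. Thus
$$
y=\rho(x'+x'')\qquad\text{and}\qquad x=l(x'+x'').
$$
The first equation shows $\Cok_n(W)[l]=0$. For $y=0$ the two equations show that $\Ker_n(W)$ is $l$--divisible. This group
has finite exponent by Lemma \ref{pid}(3), so it has no $l$--torsion. \hfill $\Box$

\section{Proof of Theorem \ref{main}}

We use induction on $n$. By Proposition \ref{reduction} it suffices to treat a semi--local principal ideal domain $V$ which
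is essentially smooth over $\Z$ and has infinite residue fields. For $n\le2$ this is Lemma \ref{pid}(2).

Let $n\ge3$. The groups $\Ker_n(V)$ and $\Cok_n(V)$ are torsion by Lemma \ref{pid}(3). Fix a prime $l$, and let $P\in V[t]$
be a monic irreducible factor of the $l$--th cyclotomic polynomial. Its degree divides $l-1$. The ring $W=V[t]/P$ is a
component of $V\otimes\Z[\zeta_l]$, which is essentially smooth over $\Z[\zeta_l]$. So $W$ is a semi--local principal ideal
domain as in section 4. By Lemma \ref{compatible} the diagram
$$
\begin{CD}
K^M_n(V) @>>> K^M_n(W) @>{N_P}>> K^M_n(V)\\
@V{\rho}VV @V{\rho}VV @V{\rho}VV\\
H^n(V,n) @>>> H^n(W,n) @>{N_P}>> H^n(V,n)
\end{CD}
$$
commutes, and both rows are multiplication by $\deg P$. Hence the $l$--torsion of $\Ker_n(V)$ and $\Cok_n(V)$ injects into
that of $\Ker_n(W)$ and $\Cok_n(W)$. The latter vanishes by the induction hypothesis and Proposition \ref{notorsion}.
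As $l$ was arbitrary, $\Ker_n(V)=\Cok_n(V)=0$. \hfill $\Box$

\end{document}
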